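\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}
\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\1{\mathbf{1}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}\def\cT{\mathcal{T}}\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\Var{\mathrm{Var}}\def\Cov{\mathrm{Cov}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Markov property and number rigidity\\ of extremal Brownian Gibbs line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Infinite systems of noncolliding Brownian paths, such as the bulk and edge limits of the Dyson model, are described locally by the Brownian Gibbs property. We prove that every extremal system with this property is a Markov process, and that its configuration at each time is number rigid. The system may be infinite in one or both directions, and the time interval is arbitrary. We assume no stationarity, no formula for the correlation functions, and no bound on the density or on the fluctuations. The rigidity statement holds for every point process on the line that is extremal for totally positive biorthogonal conditional laws.
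\end{abstract}

\section{Introduction}

Consider $N$ one-dimensional Brownian motions conditioned never to meet. They form the Dyson model \cite{Dys},
\[
dX_j(t)=dB_j(t)+\sum_{k\ne j}\frac{dt}{X_j(t)-X_k(t)},\qquad 1\le j\le N .
\]
This system, like any finite system of noncolliding Brownian bridges with fixed endpoints, has two conditional independence properties. The first is the {\it Brownian Gibbs property} of Corwin and Hammond \cite{CH}: given everything else, finitely many paths on a compact time interval are Brownian bridges conditioned not to collide. The second is the {\it Markov property}.

The first property is local, and it passes to nondegenerate limits as $N\to\infty$. The second involves conditioning on infinitely many particles. In the limit, the past might communicate with the future through particles that have escaped to infinity.

The Markov property of infinite systems has therefore been proved case by case. Katori and Tanemura \cite{KT} obtained it for the determinantal processes with the extended sine, Airy and Bessel kernels. Osada and Tanemura \cite{OT} proved the strong Markov property of these three processes and identified their Dirichlet forms and stochastic differential equations. Tsai \cite{Tsai} solved the infinite Dyson equation for initial data with a regular asymptotic density. Recently Assiotis and Li \cite{AL} proved the Markov property for further explicit classes of initial data. These proofs start from an explicit kernel or equation, and they need quantitative control of the distant particles.

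In this paper we show that the local property alone is responsible. {\it Every extremal Brownian Gibbs line ensemble is a Markov process} (Theorem \ref{TH:M}). Consequently, in any Brownian Gibbs line ensemble, the tail $\sigma$-field accounts for all the dependence between past and future given the present. In statistical mechanics this is called the {\it global Markov property}. It holds for the maximal and minimal states of attractive systems \cite{Gol}, but there are lattice models with extremal states for which it fails \cite{Kes}. Our proof does not use a classification of the extremal states; see \cite{AH,Dim} for that problem.

We also show that {\it the configuration at each time is number rigid} (Theorem \ref{TH:R}): the particles outside a bounded set determine how many lie inside. Rigidity is usually proved by the method of Ghosh and Peres \cite{GP}, which constructs linear statistics of small variance; see \cite{Gho,Buf} for the sine, Airy and Bessel point processes. Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM} derived it instead from the equilibrium equations of the log-gas, using translation invariance. We have neither variance estimates nor translation invariance at our disposal.

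The proof has three parts.

\smallskip\noindent
(i) If rigidity fails, there are many regions whose particle numbers are nearly independent and have large variance, given the particles between them.

\noindent
(ii) By monotonicity, the data outside these regions influence their particle numbers, to leading order, only through two integers. On the other hand, total positivity forces the number variances of intervals to form a tree metric, to leading order. Independent variables subject to two constraints do not behave in this way. Hence rigidity holds.

\noindent
(iii) The Desnanot--Jacobi identity expresses a covariance between past and future by the weights of configurations with one particle more and one particle less. By rigidity this covariance vanishes in the limit, and monotonicity turns this into conditional independence.

\smallskip
The loops used in (ii) are a continuum form of double-dimer loops \cite{Ken}, obtained from Temperley--Lieb immanants \cite{RS,Lam}. The comparison of height functions is a form of cluster swapping \cite{She}.

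Section 2 contains the definitions and the main results, and Section 3 contains the proofs.

\section{Preliminaries and main results}

We identify a locally finite set $X\subset\R$ with its counting measure. Thus $X(A)$ is the number of points in $A$, and $X_A$ is the restriction to $A$. We put $I(r)=(-r,r)$. A point process $X$ is {\it number rigid} if, for every bounded Borel set $A$, $X(A)$ is almost surely a function of $X_{A^c}$.

Let $T\subset\R$ be an open interval. A {\it line ensemble} on $T$ is a random finite or countable set of continuous paths $x:T\to\R$, no two of which meet, such that $\Xi(t)=\sum_x\delta_{x(t)}$ is almost surely locally finite for each $t$. The paths carry no labels.

For $a<t<b$ in $T$ and a bounded open interval $I$, let $\cF_t(I,a,b)$ be the $\sigma$-field generated by the paths with $x(t)\notin I$, and by the restrictions of the remaining paths to $T\setminus(a,b)$. The ensemble is {\it Brownian Gibbs} if, given any such $\sigma$-field, the remaining paths on $[a,b]$ are independent Brownian bridges conditioned to lie in $I$ at time $t$ and to meet neither each other nor the given paths. Forgetting the labels of an ensemble with the Gibbs property of \cite{CH} and locally finite configurations gives such an ensemble.

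The {\it tail $\sigma$-field} $\cT$ consists of the events that are unaffected by altering finitely many paths on a compact time interval. For each $t$ it is the decreasing intersection of $\cF_t(I,a,b)$ as $I\uparrow\R$ and $(a,b)\uparrow T$. The ensemble is {\it extremal} if $\cT$ is trivial. As usual, this means that its law is an extreme point of the set of Gibbs laws; see \cite[Chapter 7]{Geo}.

Our main results are the following.

\begin{thm}\label{TH:M}
Every extremal Brownian Gibbs line ensemble is a Markov process. That is, for each $t\in T$, $(\Xi(s))_{s\le t}$ and $(\Xi(s))_{s\ge t}$ are conditionally independent given $\Xi(t)$.
\end{thm}

\begin{thm}\label{TH:R}
For every extremal Brownian Gibbs line ensemble and each $t\in T$, the point process $\Xi(t)$ is number rigid.
\end{thm}

Theorem \ref{TH:R} is a case of a statement in which Brownian motion does not appear. Let $S\subset\R$ be a bounded Borel set carrying a finite measure $\mathsf m$. Let $\phi_i,\psi_i$, $1\le i\le N$, be bounded real Borel functions on $S$ such that
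\[
\Delta_-(x)=\det[\phi_i(x_j)]>0,\qquad \Delta_+(x)=\det[\psi_i(x_j)]>0
\]
for all $x_1<\dots<x_N$ in $S$. The law on $N$-point subsets of $S$ with density proportional to $\Delta_-\Delta_+$ with respect to $\mathsf m^{\otimes N}$ is called a {\it totally positive ensemble}, or {\it TP ensemble}. Unless stated otherwise, $\mathsf m$ is Lebesgue measure.

\begin{thm}\label{TH:TP}
Let $X$ be a point process on $\R$ and let $r_n\uparrow\infty$. Let $\cO_n$ be decreasing $\sigma$-fields with trivial intersection. Suppose that $X_{I(r_n)^c}$ is $\cO_n$-measurable, and that the conditional law of $X_{I(r_n)}$ given $\cO_n$ is a TP ensemble on $I(r_n)$, with $\cO_n$-measurable data $N,\phi_i,\psi_i$. Then $X$ is number rigid.
\end{thm}

\begin{cor}\label{C}
{\rm (i)} In any Brownian Gibbs line ensemble, the past and the future at time $t$ are conditionally independent given $\Xi(t)$ and $\cT$. Moreover, for bounded Borel $A$, $\Xi(t)(A)$ is determined by $\Xi(t)_{A^c}$ and $\cT$.

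\noindent{\rm (ii)} The parabolic Airy wanderer line ensembles of \cite[Proposition 1.7]{Dim} are Markov processes and are number rigid at each time.
\end{cor}

\noindent{\bf Remark.} (i) Extremality cannot be dropped. A single Brownian bridge on $(-1,1)$ whose two endpoints equal the same random sign is Gibbs but not Markov. A finite system with a random number of paths need not be rigid.

\noindent(ii) Theorem \ref{TH:M} concerns deterministic times. We do not prove the strong Markov property of \cite{OT} in this generality. Nor do we prove that any particular scaling limit is extremal.

\section{Proof of theorems}

\subsection{Some properties of totally positive ensembles}

The {\it height function} of a finite configuration $X$ is $H(q)=X((-\infty,q])$. For a TP ensemble we set
\[
d(q,q')=\Var\big(H(q')-H(q)\big).
\]
If the configuration on a subset of $S$ is prescribed, the remaining points again form a TP ensemble. To see this, pass to the linear combinations of the $\phi_i$ that vanish at the prescribed points, and change their sign at each prescribed point. Do the same for the $\psi_i$.

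A {\it Bernoulli sum} is a finite sum of independent $\{0,1\}$-valued variables. We use the following standard facts about a Bernoulli sum $Y$ of variance $\sigma^2$. Its fourth central moment is at most $3\sigma^4+\sigma^2$. Its largest atom is comparable to $(1+\sigma)^{-1}$. It satisfies $|\E e^{iY}|\ge e^{-C\sigma^2}$, and it is asymptotically normal as $\sigma\to\infty$. In particular, weak convergence of centred and rescaled Bernoulli sums with diverging scale implies convergence of the variances. Also, if two sequences of Bernoulli sums are at total variation distance $o(1)$ and one variance diverges, then the ratio of the variances tends to $1$.

The next lemma is the analogue of the reality of roots for dimers on an annulus; see \cite{Ken}.

\begin{lem}\label{L:B}
In a TP ensemble with arbitrary $\mathsf m$, the number of points in an interval $A$ is distributed as a Bernoulli sum.
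\end{lem}

\begin{proof}
By approximation we may take $S$ finite. Move the points to the right of $A$ to the far left, and multiply the functions there by $(-1)^{N-1}$. This preserves the determinants, so we may assume that $A$ is a final segment of $S$.

The generating function of $X(A)$ is proportional to $\det[\int\phi_i\psi_jz^{\1_A}d\mathsf m]$. Suppose that it vanishes at some $z\notin(-\infty,0]$. Then there is a nonzero complex combination $F$ of the $\phi_i$ such that $G=z^{\1_A}F$ is orthogonal to all $\psi_j$. By the theorem of Gantmacher and Krein \cite[Chapter V]{GK}, a real combination of the $\phi_i$ has at most $N-1$ sign changes, and a nonzero real function orthogonal to all $\psi_j$ has at least $N$. Here zeros are ignored.

For uniform $\theta$, the mean number of sign changes of $\mathrm{Re}(e^{i\theta}F)$ is $\pi^{-1}$ times the sum of the angles between consecutive nonzero values of $F$. Passing from $F$ to $G$ changes at most one angle, and by less than $\pi$. This is a contradiction. Hence all roots lie in $(-\infty,0]$.
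\end{proof}

\begin{lem}\label{L:Palm}
Let $Q$ be a TP ensemble, and let $Q^x$ be $Q$ conditioned to contain the point $x$. For every interval $A$,
\[
1+\Var_{Q^x}X(A)\ge c\,\Var_QX(A)
\]
with an absolute constant $c>0$.
\end{lem}

\begin{proof}
Adding a suitable atom at $x$ to $\mathsf m$ gives the TP ensemble $(Q+Q^x)/2$. Under it, $X(A)$ is a Bernoulli sum of variance at least $\frac12\Var_QX(A)$. Its largest atom is at least half of the largest atom under $Q^x$. The estimate of the largest atom gives the claim.
\end{proof}

We use the following theorem of Rhoades and Skandera \cite{RS}, in the form given in \cite[Section 3]{Lam}. Let $\Delta$ denote the maximal minors of a real $N\times2N$ matrix with ordered column set $W$, and suppose that they are nonnegative. Then there are numbers $c(W,\pi)\ge0$, indexed by the noncrossing perfect matchings $\pi$ of $W$ and polynomial in the entries, such that
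\begin{equation}\label{TL}
\Delta(X)\Delta(X')=\sum_{\pi\text{ compatible with }(X,X')}c(W,\pi)
\end{equation}
for every partition of $W$ into $N$-point sets $X,X'$. Compatible means that each arc of $\pi$ joins a point of $X$ to a point of $X'$.

\begin{lem}\label{L:loop}
Let $H,H'$ be the height functions of two independent samples of a TP ensemble. On an extended probability space there are a finite family $\cL$ of disjoint simple loops in the plane, and signs $\varepsilon_L$ that are independent and uniform given $\cL$, such that for each $q$, almost surely,
\begin{equation}\label{loop}
H(q)-H'(q)=\sum_{L\in\cL}\varepsilon_L\1(q\text{ is inside }L).
\end{equation}
The number $\nu(q,q')$ of loops separating $q$ from $q'$ satisfies
\begin{equation}\label{conc}
\E\nu(q,q')=2d(q,q'),\qquad \Var\,\nu(q,q')\le 2d(q,q').
\end{equation}
\end{lem}

\begin{proof}
The samples $X,X'$ are almost surely disjoint. Apply \eqref{TL} to both $\Delta_-$ and $\Delta_+$. Draw the first matching below the real line and the second above it. Their union is $\cL$. Given $\cL$, all compatible partitions have the same weight, and each loop has two alternating assignments of its points to $X$ and $X'$. Orient each loop so that it crosses the line upwards at the points of $X$. Then $H-H'$ is, up to a fixed sign, the total winding number. This gives \eqref{loop}.

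Let $p_i$ be the parameters of the Bernoulli sum $H(q')-H(q)$, where $q<q'$. By \eqref{loop},
\[
\E(\cos\theta)^{\nu(q,q')}=\big|\E e^{i\theta(H(q')-H(q))}\big|^2
=\prod_i\big(1-2p_i(1-p_i)(1-\cos\theta)\big).
\]
So $\nu(q,q')$ is a Bernoulli sum with parameters $2p_i(1-p_i)$.
\end{proof}

\begin{lem}\label{L:tree}
{\rm (i)} For a TP ensemble and points $q_1,\dots,q_4$, the numbers $d_{ij}=d(q_i,q_j)$ satisfy
\begin{equation}\label{four}
d_{13}+d_{24}\le\max\{d_{12}+d_{34},\,d_{14}+d_{23}\}+C\max_{i,j}\sqrt{d_{ij}} .
\end{equation}
{\rm (ii)} Consider TP ensembles and points $q_0,\dots,q_p$ depending on $v\to\infty$, with $d(q_i,q_j)=O(v)$ for $i,j\ge1$. Put $\sigma^2=\max\{d(q_0,q_1),v\}$. Along a subsequence, the centred version of
\[
\Big(\frac{H(q_1)-H(q_0)}{\sigma},\ \frac{H(q_2)-H(q_1)}{\sqrt v},\dots,\frac{H(q_p)-H(q_1)}{\sqrt v}\Big)
\]
converges, together with its covariance matrix, to a Gaussian vector. If $\sigma/\sqrt v\to\infty$, the first coordinate of the limit is independent of the others.
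\end{lem}

\begin{proof}
The complementary regions of the loops form a tree, and $\nu$ is the distance in this tree. So $\nu$ satisfies \eqref{four} without the error term, and (i) follows from \eqref{conc}.

In (ii) the fourth moments are bounded. Given $\cL$, the difference of two independent copies of the vector is a sum of independent symmetric terms of size $O(v^{-1/2})$. By polarization, its conditional covariance matrix is linear in the $\nu(q_i,q_j)$. By \eqref{conc}, this matrix differs from its mean by $O(v^{-1/2})$ in probability. Hence the difference is asymptotically Gaussian, and by Cram\'er's decomposition theorem so is the vector itself. Finally, \eqref{loop} gives
\[
|\Cov(H(q_1)-H(q_0),H(q_i)-H(q_1))|\le d(q_1,q_i)=O(v),
\]
which proves the last assertion.
\end{proof}

We next compare height functions. Let $X,X'$ be $N$-point configurations and let $s\ge0$ be an integer. Define $\hat X,\hat X'$ by their height functions $H\wedge(H'+s)$ and $(H-s)\vee H'$. Then
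\begin{equation}\label{swap}
\Delta_\pm(X)\Delta_\pm(X')\le\Delta_\pm(\hat X)\Delta_\pm(\hat X').
\end{equation}
Indeed, common points remain common and can be treated as prescribed. So we may assume that $H-H'$ is a walk with steps $\pm1$. Each arc of a compatible matching joins an up-step and a down-step between the same two levels. The operation reflects the part of the walk above level $s$. Hence the matching remains compatible, and \eqref{swap} follows from \eqref{TL}.

In coordinates, the operation takes the maximum and the minimum of the two vectors
\begin{equation}\label{pad}
(x_1,\dots,x_N,+\infty,\dots,+\infty),\qquad(-\infty,\dots,-\infty,x_1',\dots,x_N')
\end{equation}
of length $N+s$. We can therefore use the following theorems on a finite product of totally ordered measure spaces \cite{KR}.
\begin{itemize}
\item (Four functions) If $f_i\ge0$ and $f_1(a)f_2(b)\le f_3(a\vee b)f_4(a\wedge b)$, then $\int f_1\int f_2\le\int f_3\int f_4$.
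\item (Holley) If probability densities satisfy $f_1(a)f_2(b)\le f_1(a\vee b)f_2(a\wedge b)$, then $f_1$ stochastically dominates $f_2$.
\item (FKG) If this holds with $f_1=f_2$, then increasing functions are nonnegatively correlated.
\end{itemize}
By Strassen's theorem, stochastic domination gives an ordered coupling.

A {\it constraint} on a TP ensemble prescribes the configuration on a set $S_0$ and the height function on a set $S_1$. Both sets are finite unions of intervals and points.

\begin{lem}\label{L:comp}
Let $s\ge0$ be an integer.

\noindent{\rm (i)} Consider two constraints with the same sets $S_0,S_1$ and the same configuration on $S_0$. If the prescribed heights satisfy $H\le H'+s$ on $S_1$, the two conditional laws can be coupled so that $H\le H'+s$ everywhere.

\noindent{\rm (ii)} Under a constraint, the law $P$ of $(H(q_1),\dots,H(q_p))$ satisfies
\[
P(h)P(h')\le P\big(h\wedge(h'+s)\big)\,P\big((h-s)\vee h'\big).
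\]
\end{lem}

\begin{proof}
In each coordinate of \eqref{pad}, use Lebesgue measure plus unit atoms at the prescribed points and at $\pm\infty$. If $X,X'$ satisfy the respective constraints, so do $\hat X,\hat X'$. Thus (i) follows from \eqref{swap} and Holley's theorem, and (ii) follows from \eqref{swap} and the four functions theorem.
\end{proof}

\subsection{Consequences of non-rigidity}\label{S:block}

In Sections \ref{S:block}--\ref{S:rig} we assume the hypotheses of Theorem \ref{TH:TP}. Distances between laws are total variation distances. We say that an independence property, conditional or not, holds {\it up to $\epsilon$} if the joint law is within $\epsilon$ of a law for which it holds exactly. Recall that if two laws are within $\epsilon$, their conditional laws given any $\sigma$-field are within $2\epsilon$ on average.

\begin{lem}\label{L:TV}
Let $I$ be a bounded interval and let $\zeta$ be a random variable with finitely many values.

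\noindent{\rm (i)} As $n\to\infty$, $(\zeta,X_I)$ and $\cO_n$ are independent up to $o(1)$.

\noindent{\rm (ii)} As $r\to\infty$, $X_I$ and $X_{I(r)^c}$ are conditionally independent given $X_{I(r)\setminus I}$, up to $o(1)$.
\end{lem}

\begin{proof}
For large $n$, the conditional law of $X_I$ given $\cO_n$ has a density with respect to the Poisson law, and so does its conditional law given $X_{I^c}$. The conditional densities in (i) form a reverse martingale. Those of $X_I$ given $X_{I(r)\setminus I}$ form a closed martingale. Both converge in $L^1$.
\end{proof}

\begin{lem}\label{L:dich}
Let $z_r=\E[e^{iX(I(r))}\mid X_{I(r)^c}]$. If $X$ is not number rigid, then $z_r\to0$ in $L^2$.
\end{lem}

\begin{proof}
Put $w_r=e^{iX(I(r))}\bar z_r$. For $r<r'$, conditioning on $X_{I(r)^c}$ gives $\E[w_{r'}\bar w_r]=\E|z_{r'}|^2$. Hence
\[
\E|w_{r'}-w_r|^2=\E|z_r|^2-\E|z_{r'}|^2 .
\]
So $\E|z_r|^2$ decreases to a limit $a$, and $w_r$ converges in $L^2$ to some $w$. Since $w_r$ is $\cO_n$-measurable for $r\ge r_n$, the limit $w$ is constant. We have $\E w=a=\E|w|^2$, so $a\in\{0,1\}$. If $a=1$, then $|z_r|=1$ almost surely for every $r$. As the numbers $e^{ik}$, $k\in\Z$, are distinct, $X$ is then number rigid.
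\end{proof}

Suppose from now on that $X$ is not number rigid. Fix an integer $m$, to be chosen in Section \ref{S:rig}. For radii $\rho_1<\dots<\rho_m$ put
\[
\Phi_j=X(I(\rho_j)),\qquad N_j^+=X((\rho_{j-1},\rho_j]),\qquad N_j^-=X((-\rho_j,-\rho_{j-1}]),
\]
where $j\ge2$ in the last two definitions. An {\it exploration} reveals $X$ on a growing set and stops according to what it has seen. Conditioning on its outcome amounts to prescribing the configuration on the revealed set.

\begin{prop}\label{P:block}
There is an absolute constant $K>2$ with the following property. For each $v\in\N$ there are radii $\rho_1<\dots<\rho_m<\rho'$ and an exploration inside $I(\rho')$, with $\sigma$-field $\cD$, which reveals in particular $I(\rho')\setminus I(\rho_m)$, such that the following hold as $v\to\infty$.

\noindent{\rm (a)} $X_{I(\rho_m)}$ and $X_{I(\rho')^c}$ are conditionally independent given $\cD$, up to $o(1)$.

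\noindent{\rm (b)} With probability $1-o(1)$, the conditional law given $\cD$ has two properties. The variables $\Phi_1,(N_2^-,N_2^+),\dots,(N_m^-,N_m^+)$ are independent up to $o(1)$. The law of $\Phi_j$ is within $o(1)$ of a Bernoulli sum with variance in $[2K^{j-1}v,K^jv]$.
\end{prop}

\begin{proof}
Let $\epsilon=e^{-v^2}$. We choose $0=\rho_0'<\rho_1<\rho_1'<\dots<\rho_m<\rho_m'=\rho'$ successively. Call $A_j=I(\rho_j)\setminus I(\rho_{j-1}')$ the $j$th block and $I(\rho_j')\setminus I(\rho_j)$ the $j$th buffer. By Lemmas \ref{L:TV}(i) and \ref{L:dich}, we can take $\rho_j$ so large that
\[
\E\big|\E[e^{iX(A_j)}\mid X_{A_j^c}]\big|\le\epsilon .
\]
By Lemma \ref{L:TV}(ii), we can then take $\rho_j'$ so large that the configurations inside and outside the $j$th buffer are conditionally independent given that buffer, up to $\epsilon$. Given all the buffers, the blocks are therefore independent up to $O(\epsilon)$, and each conditional expectation of $e^{iX(A_j)}$ has mean modulus at most $\epsilon$.

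By Lemma \ref{L:TV}(i), we can fix a TP ensemble $Q^*$ on an interval larger than $I(\rho')$ whose restriction to $I(\rho')$ is within $\epsilon$ of the law of $X_{I(\rho')}$. The exploration first reveals all buffers. Then, for $j=1,\dots,m$ in turn, it reveals $A_j$ in order of decreasing $|x|$. Stage $j$ ends when the $Q^*$-conditional variance of $\Phi_j$ is at most $K^jv$, or when $A_j$ is exhausted.

Property (a) follows from the choice of $\rho'_m$. It suffices to prove (b) under $Q^*$. If the blocks were exactly independent, they would remain so during the exploration, and the law of the $j$th block would change only in stage $j$. Hence, outside an event of probability $O(\sqrt\epsilon)$, these statements hold with error $O(\sqrt\epsilon)$ at the beginning and the end of each stage. We work outside this event. All the conditional laws are TP ensembles, so each $\Phi_j$ is always a Bernoulli sum.

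At the beginning of stage $j$, the conditional expectation of $e^{i\Phi_j}$ is $O(\sqrt\epsilon)$. So the variance of $\Phi_j$ is at least $cv^2$, which exceeds $K^jv$ for large $v$. If $A_j$ were exhausted, this variance would be $0$ for $j=1$. For $j\ge2$ it would equal the variance of $\Phi_{j-1}$, which is at most $(1+o(1))K^{j-1}v$ by induction. So the threshold is reached.

The variance moves continuously except when a point is found. By Lemma \ref{L:Palm}, for large $v$ it can then drop only by an absolute factor $K_0>1$. With $K=2K_0$, stage $j$ thus ends with variance in $[2K^{j-1}v,K^jv]$. The later stages change the law of $\Phi_j$ by $o(1)$.
\end{proof}

\subsection{Dependence on the exterior}

We keep the notation of Proposition \ref{P:block}. For each $v$, pass to a subsequence of the intervals $I(r_n)$, written $I_1\subset I_2\subset\cdots$, and renumber the $\cO_n$ accordingly. By Lemma \ref{L:TV}(i) we can arrange that $I_1$ contains the closure of $I(\rho')$, and that $X_{I_k}$ and $\cO_{k+1}$ are independent up to $1/v$ for every $k$.

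For $k<n$, let $H$ be the height function of $X_{I_n}$, and put $c_\pm=H(\pm\rho_m)$ and $J_k=I_{k+1}\setminus I_k$. We use three $\sigma$-fields $\cB\subset\cA\subset\cY$:
\[
\cB=\sigma\big(\cO_n,\cD,X_{(I(\rho_m)\cup J_k)^c}\big),\qquad
\cA=\sigma(\cB,c_-,c_+),\qquad
\cY=\sigma\big(\cO_n,\cD,X_{I(\rho_m)^c}\big).
\]
Since $\cD\subset\cB\subset\sigma(\cD,X_{I_k\setminus I(\rho')},\cO_{k+1})$, Proposition \ref{P:block}(a) gives
\begin{equation}\label{BD}
\E\big\|\mathrm{Law}(X_{I(\rho_m)}\mid\cB)-\mathrm{Law}(X_{I(\rho_m)}\mid\cD)\big\|\to0\qquad(v\to\infty),
\end{equation}
uniformly in $k$ and $n$.

Let $\mathbf H\in\Z^{2m}$ be the vector of the heights $H(\pm\rho_j)$. Let $\mathbf a$ be a coordinatewise median of $\mathbf H-c_-$ given $\cD$, and put
\[
Z=(\mathbf H-c_--\mathbf a)/\sqrt v .
\]
Fix a countable family of increasing Lipschitz functions $\varphi:\R^{2m}\to[0,1]$ that determines weak convergence.

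\begin{prop}\label{P:mem}
One can choose $k=k(v)<n=n(v)$ so that, for every $\varphi$ in the family,
\[
\E[\varphi(Z)\mid\cY]-\E[\varphi(Z)\mid\cA]\to0\quad\text{in }L^2\qquad(v\to\infty).
\]
\end{prop}

\begin{proof}
Let $\lambda$ be the Lipschitz constant of $\varphi$ for the maximum norm. Let $y$ be the restriction of $H$ to $I_n\setminus I(\rho_m)$. Suppressing the dependence on $\cO_n$ and $\cD$, write $F(y)=\E[\varphi(Z)\mid\cY]$. Since the determinants are positive, $F(y')$ is defined for every exterior height function $y'$ that agrees with $y$ on $I_1\setminus I(\rho_m)$. Put
\[
f_k(y)=\sup\{F(y'):\ y'=y\text{ on }I_k\setminus I(\rho_m),\ \ y'\le y+1\},\qquad 1\le k\le n .
\]
These functions are universally measurable and decrease in $k$. With $\delta_k=f_k-f_{k+1}$, we have
\begin{equation}\label{fk}
0\le f_k-F\le\lambda/\sqrt v,\qquad\sum_{k<n}\delta_k\le1 ,
\end{equation}
where the first upper bound comes from Lemma \ref{L:comp}(i).

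Fix $k$ and put $G=f_{k+1}$. If $y'=y$ off $J_k$ and $y'\le y+1$, then every competitor for $f_{k+1}(y')$ is a competitor for $f_k(y)$. Therefore
\begin{equation}\label{unit}
G(y')\le G(y)+\delta_k(y).
\end{equation}

Now condition on $\cA$, which determines $y$ off $J_k$. Let $P(h)$ be the conditional probability that $\mathbf H=h$, and let $g(h)=\E[G\mid\cA,\mathbf H=h]$. If $h'\le h+1$, Lemma \ref{L:comp}(i) couples the two conditional laws so that $y'\le y+1$. By \eqref{unit},
\begin{equation}\label{step}
|g(h)-g(h')|\le\frac{\E[\delta_k\mid\cA]}{P(h)\wedge P(h')}\qquad\text{if }|h-h'|_\infty\le1 .
\end{equation}

Choose an integer $R$ with $\P(\Phi_m>R)\le1/v$, and put $\eta=v^{-1}(R+1)^{-2m}$. Neither depends on $k$ or $n$. Call $h$ good if $0\le h-c_-\le R$ and $P(h)\ge\eta$. Then $\mathbf H$ is good with probability at least $1-2/v$.

Let $h,h'$ be good. By Lemma \ref{L:comp}(ii), $P(h\vee h')\ge\eta^2$, and hence
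\[
P\big((h\vee h')\wedge(h+s)\big)\ge\eta^3,\qquad s=0,\dots,R .
\]
These vectors lead from $h$ to $h\vee h'$ in steps of maximum norm at most $1$. The same holds for $h'$. So \eqref{step} gives $|g(h)-g(h')|\le2R\eta^{-3}\E[\delta_k\mid\cA]$.

Given $\cA$, the vector $Z$ is a function of $\mathbf H$. Using \eqref{fk}, we obtain
\[
\E\,\Var(F\mid\cA)=\E\,\Cov(\varphi(Z),F\mid\cA)
\le\frac{\lambda}{\sqrt v}+\E\big|\Cov(\varphi(Z),g(\mathbf H)\mid\cA)\big|
\le\frac{\lambda}{\sqrt v}+\frac4v+\frac{2R}{\eta^3}\,\E\delta_k .
\]
By \eqref{fk}, some $k<n$ has $\E\delta_k\le v/(n-1)$ for each of the first $v$ functions $\varphi$. It remains to take $n>1+2Rv^2\eta^{-3}$.
\end{proof}

\subsection{Proof of Theorems \ref{TH:TP} and \ref{TH:R}}\label{S:rig}

\noindent{\it Proof of Theorem \ref{TH:TP}.}
Suppose that $X$ is not rigid. By \eqref{BD}, we can select for each $v$ a value of the data in $\cB$ such that the conditional law $Q_v$ has three properties. It satisfies the conclusions of Proposition \ref{P:block}(b). Its restriction to $I(\rho_m)$ is within $o(1)$ of the conditional law given $\cD$. Finally, the convergence in Proposition \ref{P:mem} holds under $Q_v$. Each $Q_v$ is a TP ensemble.

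We work under $Q_v$ and pass to subsequences freely. We may assume that
\[
v^{-1}\Var\,\Phi_j\to s_j\in[2K^{j-1},K^j].
\]

\smallskip\noindent{\it Step 1: $\Var\,N_j^\pm\le(2K^j+o(1))v$.}
For a loop $L$ in Lemma \ref{L:loop}, put
\[
e_j(L)=\1(\rho_j\text{ is inside }L)-\1(-\rho_j\text{ is inside }L).
\]
By approximate independence and the bound on fourth moments,
\[
\E\sum_Le_{j-1}(L)\big(e_j(L)-e_{j-1}(L)\big)=2\,\Cov(\Phi_{j-1},\Phi_j-\Phi_{j-1})=o(v).
\]
Each summand is nonpositive, and it is at most $-1$ if $e_{j-1}(L)\notin\{0,e_j(L)\}$. By \eqref{conc}, the number of loops with $e_{j-1}\ne0$ is of order $v$. So with probability $1-o(1)$ some loop $L_0$ has $e_j(L_0)=e_{j-1}(L_0)\ne0$. This loop separates $\{\rho_{j-1},\rho_j\}$ from $\{-\rho_{j-1},-\rho_j\}$.

Any loop that separates $\rho_{j-1}$ from $\rho_j$ is disjoint from $L_0$. It therefore separates one of these two points from the other three points. Hence
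\[
\nu(\rho_{j-1},\rho_j)\le\nu(-\rho_j,\rho_j)+\nu(-\rho_{j-1},\rho_{j-1})
\]
with probability $1-o(1)$. Now \eqref{conc} gives the claim for $N_j^+$, and $N_j^-$ is treated in the same way.

Let $\sigma^2=\max\{\Var\,c_-,v\}$. By Lemma \ref{L:tree}(ii), the centred versions of $c_-/\sigma$, $\Phi_1/\sqrt v$ and $N_j^\pm/\sqrt v$ converge to jointly Gaussian variables $\gamma$, $\xi_1$ and $\xi_j^\pm$. The variables $\xi_1,(\xi_2^-,\xi_2^+),\dots,(\xi_m^-,\xi_m^+)$ are independent. The centred version of $(c_+-c_-)/\sqrt v$ converges to
\[
\Phi=\xi_1+\sum_{j\ge2}(\xi_j^-+\xi_j^+).
\]
The mean of $Z$ is bounded, so we may assume that $Z$ converges jointly with these variables to a Gaussian vector $Z_\infty$.

\smallskip\noindent{\it Step 2: conditional laws converge.}
Put $g_v(c)=Q_v[\varphi(Z)\mid c_-,c_+]$, where $c=(c_-,c_+)$. Apply Lemma \ref{L:comp}(i) with $s=\max\{c_-'-c_-,\,c_+'-c_+,\,0\}$. For any two possible values $c,c'$ this gives
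\begin{equation}\label{lip}
g_v(c')\le g_v(c)+\frac{\lambda}{\sqrt v}\Big(\big|(c_+'-c_-')-(c_+-c_-)\big|+\max\{c_--c_-',0\}\Big).
\end{equation}
We claim that $g_v$ differs by $o(1)$, in probability, from the continuous function $\E[\varphi(Z_\infty)\mid\gamma,\Phi]$ evaluated at the normalized values of $c_-$ and $c_+-c_-$.

If $\sigma/\sqrt v$ is bounded, \eqref{lip} shows that the $g_v$ are uniformly Lipschitz in the normalized variables. The claim then follows from the Arzel\`a--Ascoli theorem and joint weak convergence.

If $\sigma/\sqrt v\to\infty$, then $\gamma$ is standard normal and independent of $Z_\infty$. By \eqref{lip}, up to an error $O(\lambda\delta)$, the value of $g_v$ lies between its averages over two boxes. Both have width $\delta$ around the given value of $\Phi$, and they lie on either side of the given value of $\gamma$. By independence, both averages tend to the mean of $\varphi(Z_\infty)$ given that $\Phi$ lies in that interval. Using a finite grid of boxes on a compact set and letting $\delta\to0$ proves the claim.

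Combine the claim with Proposition \ref{P:mem}. We can then select data in $\cY$, for each $v$, such that the conditional law of $Z$ converges to a Gaussian law whose covariance is that of $Z_\infty$ given $(\gamma,\Phi)$. These conditional laws come from TP ensembles. So the variances of interval counts converge, and the limiting variances satisfy \eqref{four} without the error term.

For $q_1<\dots<q_4$, let $A,B,C$ be the limits of the counts in the three consecutive intervals. We have
\[
d_{13}+d_{24}-d_{14}-d_{23}=-2\Cov(A,C),\qquad
d_{13}+d_{24}-d_{12}-d_{34}=2\Cov(B,A+B+C).
\]
Thus, for points $q_i$ among the $\pm\rho_j$, it is impossible that
\begin{equation}\label{bad}
\Cov(A,C\mid\gamma,\Phi)<0\quad\text{and}\quad\Cov(B,A+B+C\mid\gamma,\Phi)>0 .
\end{equation}

\smallskip\noindent{\it Step 3: \eqref{bad} occurs when $m$ is large.}
Let $\Pi$ be the orthogonal projection in $L^2$ onto the span of $\gamma$ and $\Phi$. We have
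\[
\Cov(\xi_j^-+\xi_j^+,\Phi)=\Var(\xi_j^-+\xi_j^+)=s_j-s_{j-1}\ge K^{j-1}.
\]
So for each $j\ge2$ we can select a sign for which $\Cov(\xi_j^\pm,\Phi)\ge(s_j-s_{j-1})/2$. For that sign, the Cauchy--Schwarz inequality gives $\Var\,\xi_j^\pm\ge K^{j-1}/4$.

By Bessel's inequality and Step 1, $\sum_jK^{-j}\|\Pi\xi_j^\pm\|^2\le4$ for either sign. Hence there are nine consecutive indices $j_0,\dots,j_0+8$ on which
\[
\|\Pi\xi_j^\pm\|^2\le C_1K^{j_0}/m ,
\]
where $C_1$ depends only on $K$. Five of these indices have the same selected sign, say $+$.

Consider the vectors $\Pi\xi_j^+$ for the first, third and fifth of them. They lie in a space of dimension at most two, and they have positive inner product with $\Phi$. So two of them, with indices $j<j'$, have positive inner product with each other. Take
\[
A=\xi_j^+,\qquad B=\sum_{j<i<j'}\xi_i^+,\qquad C=\xi_{j'}^+ .
\]
Then $\Cov(A,C\mid\gamma,\Phi)=-\langle\Pi A,\Pi C\rangle<0$. The sum $B$ contains one of the five indices, so
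\[
\Cov(B,A+B+C\mid\gamma,\Phi)=\Var\,B-\langle\Pi B,\Pi(A+B+C)\rangle
\ge\frac{K^{j_0-1}}4-\frac{81\,C_1K^{j_0}}m .
\]
This is positive for a large absolute constant $m$. Thus \eqref{bad} holds, which is a contradiction. \qed

\medskip\noindent{\it Proof of Theorem \ref{TH:R}.}
We may take $t=0$. From now on let $X=\Xi(0)$, $I_n=I(n)$ and $\cF_n=\cF_0(I_n,a_n,b_n)$, where $[a_n,b_n]\uparrow T$.

Condition on $\cF_n$. The paths that lie in $I_n$ at time $0$ have given endpoints $u_i$ at time $a_n$ and $v_i$ at time $b_n$. They stay between two given paths, which may be $\mp\infty$. Let $\mathsf q$ be the transition density of Brownian motion killed on these two paths. By the Karlin--McGregor formula \cite{KM}, $X_{I_n}$ has density proportional to $\Delta_-\Delta_+$, where
\begin{equation}\label{KM}
\Delta_-(x)=\det[\mathsf q(a_n,u_i;0,x_j)],\qquad\Delta_+(x)=\det[\mathsf q(0,x_j;b_n,v_i)].
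\end{equation}
Both determinants are positive, because bridges with ordered endpoints have positive probability of staying disjoint in the corridor. So Theorem \ref{TH:TP} applies with $\cO_n=\cF_n$. \qed

\subsection{Proof of Theorem \ref{TH:M}}

We keep the notation of \eqref{KM}. For $t>0$, let $\cZ(w;z,f,g)$ be the Karlin--McGregor determinant for paths on $[0,t]$ from $w$ to $z$ that stay between $f$ and $g$. We use two standard monotonicity properties; compare \cite[Section 2]{CH}.

\smallskip\noindent
(M1) The law of the noncolliding bridges is stochastically increasing in $(w,z,f,g)$.

\noindent
(M2) For $w\le w'$, the ratio $\cZ(w';z,f,g)/\cZ(w;z,f,g)$ is increasing in $(z,f,g)$.

\smallskip\noindent
To verify them, impose the constraints only on a finite grid of times. The Gaussian densities satisfy the FKG condition, and the constraints are preserved by maxima and minima. Apply Holley's theorem for (M1) and the four functions theorem for (M2), and then refine the grid.

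Fix $I=I(r)$, and work on the event that $w=X_I$ is nonempty. Let $u$ be the leftmost point of $w$. Choose $u'$ uniformly, using independent randomness, in the gap between $u$ and the next point of $w\cup\{r\}$. Let $w'$ be $w$ with $u$ replaced by $u'$. For $r<k<n$ put
\[
\cH=\sigma(\cF_n,X_{I_k},u').
\]
All limits below are taken as $k\to\infty$, with arbitrary $n=n(k)>k$.

Label the paths that lie in $I_n$ at time $0$ in increasing order, giving label $1$ to the path through $u$. Let $y=(y_i)_{i\in\Z}$ be their positions at time $0$, with $y_i=-\infty$ and $y_i=+\infty$ for the missing labels below and above. By \eqref{swap} and \eqref{pad}, the law of $y$ given $\cH$ satisfies the FKG condition. Given $\cH$ and $y$, the past and the future are independent.

Both the past and the future are stochastically increasing in $y$, if the missing labels represent the two boundaries of the corridor. Indeed, let $y\le y'$. Then $y'$ has at least as many points to the left of $I_k$, so the endpoints of the path with a given label are at least as large for $y'$. Any additional paths lie at the bottom of the system $y'$ and at the top of the system $y$. Condition on these and apply (M1).

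Define
\[
A_\pm(y)=\frac{\Delta_\pm\big((X_{I_n}\setminus\{u\})\cup\{u'\}\big)}{\Delta_\pm(X_{I_n})} .
\]
For $0<t<b_n$, let $z$ be the positions at time $t$ of the paths through $w$, and let $f,g$ be their two neighbours on $[0,t]$. Integrating out the paths through $w$ on $[0,t]$ gives
\begin{equation}\label{alpha}
A_+(y)=\E[\alpha_t\mid\cH,y],\qquad\alpha_t=\alpha_t(z,f,g)=\frac{\cZ(w';z,f,g)}{\cZ(w;z,f,g)} .
\end{equation}
By (M2), $A_+$ is increasing in $y$. In the same way, so is $A_-$.

The positive random variable $\alpha_t$ does not depend on $k$ or $n$. Hence $1/A_+$ is tight, and likewise $1/A_-$. The product $A_-A_+$ is a ratio of conditional densities. Its integral over $u'\in I$, summed over all choices of $u\in w$, has conditional mean $|I|X(I)$ given $\cF_n$ and $X_{I^c}$. So this product is tight as well. It follows that $A_-$ and $A_+$ are tight.

\begin{lem}\label{L:DJ}
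$\Cov(A_-,A_+\mid\cH)\to0$ in probability.
\end{lem}

\begin{proof}
Let $M=X_{I_k\setminus I}$. For finite sets $U,V\subset I$ of equal size, put
\[
W(U,V)=\int\Delta_-(U\cup M\cup x)\,\Delta_+(V\cup M\cup x)\,dx .
\]
The integral is over configurations $x$ in $I_n\setminus I_k$ of the required size, and it is zero if that size is negative. The conditional density of $X_I$ given $\cF_n$ and $M$ is $p(U)=\text{const}\cdot W(U,U)$, with one constant for all sizes of $U$.

Write $\phi_i,\psi_i$ for the functions in \eqref{KM}, and put $\Gamma_{ij}=\int_{I_n\setminus I_k}\phi_i\psi_j$. Laplace expansion and Andr\'eief's identity give
\[
W(U,V)=(-1)^{|U|+|M|}\det\begin{pmatrix}\Gamma&[\phi_i(x)]_{x\in U\cup M}\\ [\psi_j(x)]^{\mathsf T}_{x\in V\cup M}&0\end{pmatrix}.
\]
Take $U=V=w\cup\{u'\}$ and apply the Desnanot--Jacobi identity to the adjacent rows and columns indexed by $u,u'$. We obtain
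\[
W(w,w)W(w',w')-W(w,w')W(w',w)=W(w\setminus u,w\setminus u)\,W(w\cup u',w\cup u').
\]
Dividing by $W(w,w)^2$ gives
\begin{equation}\label{DJ}
\Cov(A_-,A_+\mid\cH)=\frac{p(w\setminus u)}{p(w)}\cdot\frac{p(w\cup u')}{p(w)} .
\end{equation}

By Theorem \ref{TH:R}, there are nonnegative integer-valued functions $N_k$ of $M$ with $\P(X(I)\ne N_k)\to0$. Integration shows that
\begin{align*}
\E\Big[\sum_{x\in w}\frac{p(w\setminus x)}{p(w)};\,X(I)=N_k\Big]&\le|I|\,\P(X(I)=N_k-1),\\
\E\Big[\frac1{N_k+1}\int_I\frac{p(w\cup x)}{p(w)}\,dx;\,X(I)=N_k\Big]&\le\P(X(I)=N_k+1).
\end{align*}
So both factors in \eqref{DJ} tend to zero in probability.
\end{proof}

Let $G$ be a function of the positions, at finitely many positive times, of the paths through $w$. For each value of $X(I)$, we assume that $G$ is increasing and uniformly continuous, with values in $[0,1]$. Let $F$ be such a function for negative times. Put $\chi(a)=a/(1+a)$.

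\begin{lem}\label{L:tr}
Let $\Theta$ be an increasing function of $y$ with values in $[0,1]$, which may depend on $k,n$ and the data in $\cH$. If $\Cov(\Theta,\chi(A_+)\mid\cH)\to0$ in probability, then $\Cov(\Theta,G\mid\cH)\to0$ in probability. The same holds with $(A_-,F)$ in place of $(A_+,G)$.
\end{lem}

\begin{proof}
Given $\cH$, reweight the law of $y$ by $1+\Theta$. By the FKG inequality, the new law dominates the old one. Couple samples $y\le y'$ of the two laws, and then couple their futures monotonically. The unprimed system has the original law. For every bounded observable $\Psi$,
\begin{equation}\label{tilt}
\E[\Psi'-\Psi\mid\cH]=\frac{\Cov(\Theta,\Psi\mid\cH)}{\E[1+\Theta\mid\cH]} .
\end{equation}
Hence the nonnegative variable $\chi(A_+(y'))-\chi(A_+(y))$ tends to zero in probability. By tightness, so does $A_+(y')-A_+(y)$. By (M2) we have $\alpha_t'\ge\alpha_t$, so \eqref{alpha} shows that $\alpha_t'-\alpha_t\to0$ in probability for each $t>0$ in $T$.

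The function $\alpha_t$ is strictly increasing in each $z_j$. To see this, obtain $\tilde z$ from $z$ by raising $z_j$ to a point $\tilde z_j$ in the gap above it. With $f,g$ suppressed, the Desnanot--Jacobi identity gives
\[
\alpha_t(\tilde z)-\alpha_t(z)=\frac{\cZ(w\setminus u;z\setminus z_j)\,\cZ(w\cup u';z\cup\tilde z_j)}{\cZ(w;z)\,\cZ(w;\tilde z)}>0 .
\]
Given $\delta>0$, let $\tilde z_j-z_j$ be the smaller of $\delta$ and half of the gap, and call the resulting difference $\kappa$. This is a positive random variable that does not depend on $k$ or $n$. By (M2), $z_j'>z_j+\delta$ implies $\alpha_t'-\alpha_t\ge\kappa$.

Therefore $z'-z\to0$ in probability for each $t$. It follows that $G'-G\to0$ in probability, and \eqref{tilt} with $\Psi=G$ completes the proof.
\end{proof}

\noindent{\it Proof of Theorem \ref{TH:M}.}
Both $\chi(a)$ and $a-\chi(a)$ are increasing. So the FKG inequality and Lemma \ref{L:DJ} give
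\[
0\le\Cov(\chi(A_-),\chi(A_+)\mid\cH)\le\Cov(A_-,A_+\mid\cH)\to0 .
\]
Let $\bar G=\E[G\mid\cH,y]$, which is increasing in $y$. Lemma \ref{L:tr} with $\Theta=\chi(A_-)$ gives $\Cov(\chi(A_-),\bar G\mid\cH)\to0$. Its version for the past, with $\Theta=\bar G$, then gives
\[
\Cov(F,G\mid\cH)=\Cov(F,\bar G\mid\cH)\to0 .
\]

The auxiliary point $u'$ can be omitted from this conditioning. Apply Lemma \ref{L:TV}(i) to finitely valued approximations of $(F,G)$. It allows us to choose $n(k)$ so large that
\[
\Cov(F,G\mid\cF_n,X_{I_k})-\Cov(F,G\mid X_{I_k})\to0
\]
in probability. By martingale convergence, $\Cov(F,G\mid X)=0$ almost surely.

Functions such as $F$ and $G$ determine finite-dimensional laws. Hence the pasts and the futures of the paths through $I$ are conditionally independent given $X$. This is trivial when $w$ is empty. Letting $I\uparrow\R$ proves the theorem. \qed

\medskip\noindent{\it Proof of Corollary \ref{C}.}
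Almost every regular conditional law given $\cT$ is trivial on $\cT$ and has the same conditional laws given the $\cF_n$ \cite[Section 7.3]{Geo}. The proofs of Theorems \ref{TH:M} and \ref{TH:R} apply to it, which gives (i).

Dimitrov \cite{Dim} proved that the laws in (ii) are extreme points of the set of Brownian Gibbs laws. Conditioning on a tail event preserves the Gibbs property, so these laws are trivial on $\cT$. Thus (ii) follows from Theorems \ref{TH:M} and \ref{TH:R}. \qed

\end{document}
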